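# Transcendental uniformly quasiregular maps and unbounded hollow domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct uniformly quasiregular self-maps of $\mathbb R^n$ of transcendental type for every $n\ge3$. One omits a value, one has a Baker domain, and one has wandering domains. We also construct quasiregular maps of transcendental type with an unbounded hollow quasi-Fatou component, whose Julia set is not the boundary of the fast escaping set. These maps show that a growth condition of Bergweiler, Fletcher and Nicks is sharp. Finally, we prove that the Julia set of every quasiregular map of transcendental type has positive capacity, is perfect, and equals the Julia set of each iterate.

## 1. Introduction

A quasiregular map $f:\mathbb R^n\to\mathbb R^n$ is of *transcendental type* if it has an essential singularity at infinity. It is *uniformly quasiregular* (uqr) if all its iterates are $K$-quasiregular for a single $K$.

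Following [BN], the Julia set $J(f)$ consists of the points $x$ such that $\mathbb R^n\setminus\bigcup_{k\ge1}f^k(N)$ has capacity zero for every neighbourhood $N$ of $x$. For maps of transcendental type it is non-empty, closed and completely invariant. Its complement is the *quasi-Fatou set*. For uqr maps we use the classical *Fatou set*, where the iterates form a normal family. A domain is *hollow* if its complement has a bounded component.

In their study of periodic domains, Nicks and Sixsmith [NS2] point out two gaps in the theory. No uqr map of transcendental type was known for $n\ge3$, and no map of transcendental type was known to have a hollow periodic domain. We fill both gaps.

### Uniformly quasiregular maps

Uqr maps, introduced by Iwaniec and Martin [IM], are the direct higher-dimensional analogue of holomorphic dynamical systems. The known uqr self-maps of $\mathbb R^n$ and $S^n$ with $n\ge 3$ have finite degree. They include conformal trap maps [IM], Mayer's power and Lattès maps [M], and the recent examples in [MP, N, FM].

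Fletcher and Nicks [FN] asked whether a transcendental example exists. The lack of one is the stated reason why Bergweiler and Nicks [BN] developed their theory without uniformity. The closest previous result is [NS2, Theorem 4]: a map of $\mathbb R^3$ whose iterates tend to infinity in its quasi-Fatou set and have *locally* bounded dilatation there.

**Theorem 1.** *For every $n\ge3$ there are uniformly quasiregular maps $F:\mathbb R^n\to\mathbb R^n$ of transcendental type of each of the following kinds.*

*(a) $F$ omits a point of $\mathbb R^n$. Its Fatou set is connected and dense, and is the basin of an attracting fixed point.*

*(b) $F$ is a translation on a half-space. Its Fatou set is connected and dense, and is a Baker domain: $F^k\to\infty$ locally uniformly there.*

*(c) $F$ has bounded hollow wandering Fatou components.*

*Write $M(r,F)=\max_{|x|=r}|F(x)|$. In (a) and (b), $\log M(r,F)=r+O(1)$. In (c), given any function $\nu(r)\to\infty$, we can arrange that $M(r,F)\le r^{\nu(r)}$ for large $r$.*

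Conjugating (a) by $x\mapsto x|x|^{\alpha-1}$ gives uqr maps of every finite positive order. Part (c) is the analogue of Baker's wandering domain [Ba2]. Without uniformity, and for $n=3$, such components were constructed by Burkart, Fletcher and Nicks [BuFN].

### Hollow periodic domains

The *fast escaping set* $A(f)$ consists of the points $x$ for which there is an $l$ with $|f^{k+l}(x)|\ge M^k(R,f)$ for all $k$. Here $R$ is large and $M^k$ is the $k$th iterate of $M(\cdot,f)$. For $f$ of transcendental type, $A(f)$ is non-empty and has no bounded components [BDF]. Bergweiler, Fletcher and Nicks [BFN] proved that $J(f)\subset\partial A(f)$, with equality if

$$\liminf_{r\to\infty}\frac{\log\log M(r,f)}{\log\log r}=\infty. \tag{1}$$

For transcendental entire functions equality always holds, and hollow Fatou components are always bounded [Ba1]. Whether these two statements hold for quasiregular maps was open; see [NS1], [BuFN] and [BR, Section 10]. Both fail.

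**Theorem 2.** *Let $n\ge2$ and $\beta<\infty$. There is a quasiregular map $F:\mathbb R^n\to\mathbb R^n$ of transcendental type such that:*

- *$F$ has an unbounded, invariant, hollow quasi-Fatou component;*
- *$J(F)\ne\partial A(F)$;*
- *the lower limit in (1) is at least $\beta$.*

Boundedness of all hollow components would have implied two further classical properties: that $J(f)$ is perfect and that $J(f^p)=J(f)$ [NS1]. These were known under additional hypotheses [BN], and are listed as open in general in [BuFN]. They are true despite Theorem 2.

**Theorem 3.** *Let $f:\mathbb R^n\to\mathbb R^n$, $n\ge2$, be quasiregular of transcendental type. Then $J(f)$ has positive capacity and is perfect, and $J(f^p)=J(f)$ for all $p\ge1$.*

### Methods

The conformal trap method makes a map conformal near a Cantor Julia set. Transcendental maps have unbounded continua of fast escaping points, which this method does not handle. Our main tool, Theorem 6, shows that distortion along thin tubes can be removed by a topological conjugacy. We apply it to versions of the Zorich maps studied in [Be] and of the map in [NS2].

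Theorems 1(c) and 2 use interpolation between power maps, as in [DS, BuFN]. We give a short construction of this in all dimensions. Theorem 3 adapts the equilibrium measure method that Okuyama and Pankka [OP] used for uqr maps of closed manifolds.

## 2. Conventions and two local lemmas

Write $x=(y,t)\in\mathbb R^{n-1}\times\mathbb R$ and $e_n=(0,1)$. For an invertible matrix $A$ put $H(A)=|A||A^{-1}|$. This quantity is submultiplicative, and it equals $1$ exactly when $A$ is conformal. Put $H_f(x)=H(Df(x))$ and $H(f)=\operatorname{ess\,sup}H_f$. For a non-constant quasiregular map, $H(f)$ and the maximal dilatation bound each other.

We use the following standard facts [R]. Non-constant quasiregular maps are open and discrete, and they preserve null sets under images and preimages. Their compositions are quasiregular and obey the chain rule almost everywhere. Locally uniform limits of $K$-quasiregular maps are $K$-quasiregular.

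**Lemma 4.** *Given $H,M\ge1$, there are $\kappa\in(0,\frac12)$ and $H'$, depending only on $n,H,M$, with the following property. Let $\psi$ be a smooth orientation-preserving embedding of $B(z,r)$ with $H_\psi\le H$ and $r|D^2\psi|\le M|D\psi|$. Then there is a smooth embedding $\tilde\psi$ of $B(z,r)$, with the same image, such that:*

- *$\tilde\psi=\psi$ at $z$ and outside $B(z,r/2)$;*
- *$H_{\tilde\psi}\le H'$;*
- *$\tilde\psi$ is a similarity on $B(z,\kappa r)$, with derivative $D\psi(z)$ if that matrix is conformal.*

*Proof.* By scaling and polar decomposition, assume that $z=\psi(z)=0$, that $r=1$, and that $S=D\psi(0)$ is positive definite with $|S|=1$. Gronwall's inequality gives $|D\psi|\le e^M$, so $D\psi(x)=S+O(|x|)$.

For small $\delta>0$ choose a smooth logarithmic cut-off $\zeta$ with values in $[0,1]$, supported in $B(0,\delta)$, equal to $1$ on some ball $B(0,\kappa)$, and satisfying $|x||\nabla\zeta(x)|\le\delta$. Put $\tilde\psi=(1-\zeta)\psi+\zeta\,\mathrm{id}$. On $\overline B(0,2\delta)$,

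$$D\tilde\psi=(1-\zeta)S+\zeta I+O(\delta).$$

For $\delta$ small in terms of $n,H,M$, this gives $|D\tilde\psi|\le2$ and $\langle D\tilde\psi\,v,v\rangle\ge|v|^2/(2H)$. Thus $\tilde\psi$ embeds this ball. It agrees with $\psi$ near the boundary sphere, so the two images of the ball coincide. ∎

For a closed ray $\ell$, let $N_r(\ell)$ be its open $r$-neighbourhood. This set is convex.

**Lemma 5.** *Given $H\ge1$, there are $R>5$, $\eta\in(0,1)$ and $C\ge1$, depending only on $n$ and $H$, with the following property. Let $\psi:N_R(\ell)\to\mathbb R^n$ be smooth with positive Jacobian, $H_\psi\le H$ and $|D^2\psi|\le\eta|D\psi|$. Then there is a diffeomorphism $\chi$ of $\mathbb R^n$, equal to the identity outside $N_{R-1}(\ell)$, such that*

$$|\chi-\mathrm{id}|,\ |D\chi|,\ |(D\chi)^{-1}|,\ |D^2\chi|\le C,\qquad\text{and}\qquad H_{\psi\circ\chi}\le2\ \text{ on }N_3(\ell).$$

*Proof.* Assume $\ell=\{se_1:s\ge0\}$. Implied constants depend only on $n$ and $H$.

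Let $\mathcal T$ be the convex set of upper triangular matrices with positive diagonal and first column $e_1$. By Gram–Schmidt, for each $A$ with $\det A>0$ there is a unique $U(A)\in\mathcal T$ such that $AU(A)$ is conformal. The map $U$ is smooth and invariant under scaling of $A$. The convex hull $\mathcal K$ of $\{U(A):H(A)\le H\}$ is a compact subset of $\mathcal T$ containing $I$.

The function $s\mapsto U(D\psi(\max(s,0)e_1))$ is $O(\eta)$-Lipschitz. Mollify it at unit scale. The result $V:\mathbb R\to\mathcal K$ differs from it by $O(\eta)$ and satisfies $|V'|+|V''|=O(\eta)$.

Given $\delta>0$, for large $R$ there is a smooth $\zeta:\mathbb R^n\to[0,1]$ with bounded second derivatives such that $\zeta=1$ on $N_3(\ell)$, $\zeta=0$ outside $N_{R-1}(\ell)$, and $\operatorname{dist}(x,\ell)|\nabla\zeta(x)|\le\delta$. To obtain it, mollify a logarithmic cut-off of $\operatorname{dist}(\cdot,\ell)$. Put

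$$\chi(x)=x+\zeta(x)\,(V(x_1)-I)(x-x_1e_1).$$

Since $(V-I)e_1=0$ and $|x-x_1e_1|\le\operatorname{dist}(x,\ell)$,

$$D\chi=(1-\zeta)I+\zeta V(x_1)+O(\delta)+O(R\eta).$$

The main term lies in $\mathcal K$. Fix $\delta$ small, then $R$, and then $\eta$ small. The four bounds follow. The map $\chi$ is a proper local diffeomorphism of $\mathbb R^n$, and hence a diffeomorphism. It preserves $N_R(\ell)$.

Let $x\in N_3(\ell)$, let $x'$ be the nearest point of $\ell$, and put $A=D\psi(x')$. Then $D\chi(x)=U(A)+O(\eta)$. Also $|\chi(x)-x'|=O(1)$, so $D\psi(\chi(x))=A+O(\eta|A|)$. Thus $H_{\psi\circ\chi}(x)=1+O(\eta)$, which is at most $2$ for small $\eta$. ∎

## 3. A straightening theorem

**Theorem 6.** *Given $H_0\ge1$, there are $R>5$ and $\varepsilon\in(0,1)$, depending only on $n$ and $H_0$, with the following property. Let $f:\mathbb R^n\to\mathbb R^n$ be non-constant and quasiregular, and let $T$ be a union of pairwise disjoint tubes $N_R(\ell_i)$. Assume:*

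*(i) Each component of $f^{-1}(T)$ lies in some $N_3(\ell_j)$ and is mapped diffeomorphically onto some $N_R(\ell_i)$. The inverse $\phi$ is smooth and satisfies*

$$H_\phi\le H_0,\qquad |D\phi|\le\varepsilon,\qquad |D^2\phi|\le\varepsilon|D\phi|.$$

*(ii) There is $H_1\ge 1$ such that $H_{f^m}\le H_1$ almost everywhere outside $T$, for all $m$.*

*Then there is a homeomorphism $\Theta$ of $\mathbb R^n$ such that $\Theta f\Theta^{-1}$ is uniformly quasiregular. Moreover, $|\Theta-\mathrm{id}|\le1$, and $\Theta=\mathrm{id}$ outside $f^{-1}(T)$.*

*Proof.* Take $R,\eta,C$ from Lemma 5 with $H=2H_0$. Put $M=C^3+C^2$ and $H_2=2H_0C^2$. Choose $\varepsilon$ with $2(M+1)\varepsilon\le\eta$ and $C\varepsilon\le\frac12$.

The open sets $T_k=f^{-k}(T)$ decrease with $k$. Each component $W$ of $T_k$ is the image of one of the tubes, say $N_R(\ell_W)$, under a smooth branch $\phi_W$ of $f^{-k}$. If $W'\subset W$ is a component of $T_{k+1}$, then $\phi_{W'}=\phi_W\circ\phi$, where $\phi:N_R(\ell_{W'})\to N_3(\ell_W)$ is as in (i).

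**Step 1: corrections.** We construct diffeomorphisms $\Theta_k$ of $\mathbb R^n$ such that, for each component $W$ of $T_k$, the map $\theta_W=\Theta_k\circ\phi_W$ satisfies

$$H_{\theta_W}\le H_2,\quad |D\theta_W|\le(C\varepsilon)^k,\quad |D^2\theta_W|\le M|D\theta_W|\quad\text{on }N_R(\ell_W), \tag{2}$$

and also $H_{\theta_W}\le2$ on $N_3(\ell_W)$. Start with $\Theta_0=\mathrm{id}$.

Given $\Theta_k$ and $W'\subset W$, put $\psi=\Theta_k\circ\phi_{W'}=\theta_W\circ\phi$. Since $\phi$ takes values in $N_3(\ell_W)$, we have $H_\psi\le2H_0$ and

$$|D^2\psi|\le(M+1)\varepsilon\,|D\theta_W\circ\phi|\,|D\phi|\le2(M+1)\varepsilon|D\psi|\le\eta|D\psi|.$$

Let $\chi_{W'}$ be the diffeomorphism given by Lemma 5. Define $X=\phi_{W'}\chi_{W'}\phi_{W'}^{-1}$ on each component $W'$ of $T_{k+1}$, and $X=\mathrm{id}$ elsewhere. This map is the identity outside $f^{-k-1}\big(\bigcup_i\overline{N_{R-1}(\ell_i)}\big)$, a closed set contained in $T_{k+1}$. Hence $X$ is a diffeomorphism of $\mathbb R^n$.

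Put $\Theta_{k+1}=\Theta_k\circ X$. Then $\theta_{W'}=\psi\circ\chi_{W'}$, and

$$|D^2\theta_{W'}|\le(\eta C^2+C)\,|D\psi\circ\chi_{W'}|\le M|D\theta_{W'}|.$$

The other required bounds follow directly from Lemma 5.

**Step 2: convergence.** Since the tubes are convex,

$$|\Theta_{k+1}-\Theta_k|\le(C\varepsilon)^{k+1},\qquad|\Theta_{k+1}^{-1}-\Theta_k^{-1}|\le C\varepsilon^{k+1}.$$

So $\Theta_k$ and $\Theta_k^{-1}$ converge uniformly to mutually inverse homeomorphisms $\Theta$ and $\Theta^{-1}$. We have $|\Theta-\mathrm{id}|\le1$, and $\Theta=\mathrm{id}$ outside $T_1$.

**Step 3: distortion.** Let $j_k(x)$ be the largest $j\le k$ with $x\in T_j$, or $0$ if there is none. With $j=j_k(x)$, we have $\Theta_k=\Theta_j$ near $x$. So (2) gives

$$D\Theta_k(x)=A\,Df^j(x)\quad\text{with }H(A)\le H_2. \tag{3}$$

Fix $m\ge1$. The quasiregular maps $G_k=\Theta_k f^m\Theta_{k+m}^{-1}$ converge locally uniformly to $\Theta f^m\Theta^{-1}$. We estimate $DG_k$ at $\Theta_{k+m}(x)$. Put $j=j_{k+m}(x)$.

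If $j\ge m$, then $j_k(f^m(x))=j-m$. By (3), $DG_k=A'A^{-1}$ with $H(A),H(A')\le H_2$.

If $j<m$, then $f^{j+1}(x)$ and $f^m(x)$ lie outside $T$. For almost every such $x$,

$$DG_k=Df^{m-j-1}(f^{j+1}(x))\;Df(f^j(x))\;A^{-1}.$$

Therefore $H(G_k)\le\max\{H_2^2,\,H_1H(f)H_2\}$. This bound is independent of $k$ and $m$. Letting $k\to\infty$ proves the theorem. ∎

## 4. Proof of Theorem 1(a) and (b)

### 4.1. Zorich maps

For a bounded Lipschitz map $h:\mathbb R^{n-1}\to\mathbb R^n$ put $\Delta(h)=\det(\partial_1h,\dots,\partial_{n-1}h,h)$. Call $h$ *admissible* if $\operatorname{ess\,inf}\Delta(h)>0$. In that case $(y,t)\mapsto e^th(y)$ is quasiregular. For a positive Lipschitz function $w$ we have $\Delta(wh)=w^n\Delta(h)$.

For $m\in(2\mathbb Z)^{n-1}$ let $O_m=\operatorname{diag}((-1)^{m_i/2})$, and let $\Gamma=\{m:\det O_m=1\}$. Let $q$ be a concave Lipschitz function on $[-1,1]^{n-1}$ that is even in each variable, vanishes on the boundary, and has $q(0)=1$. Define

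$$h_q(m+y)=\big(O_my,\ (\det O_m)\,q(y)\big),\qquad y\in[-1,1]^{n-1}.$$

This map is admissible, because $\Delta(h_q)=q-y\cdot\nabla q\ge q(0)=1$ by concavity. We use two choices:

$$q_0(y)=1-\max_i|y_i|,\qquad q_1(y)=(n-1)\Big(\sum_i\frac1{1-y_i^2}\Big)^{-1}.$$

The first is the choice in [NS2]. The second is the harmonic mean of the numbers $1-y_i^2$, so it is concave. It is smooth in the open cube. Differentiation shows that its gradient is bounded and that its second derivatives are $O(1/\min_i(1-y_i^2))$.

Put $\omega=h_{q_1}/|h_{q_1}|$ and $Z(y,t)=e^t\omega(y)$. Call the hyperplanes $\{y_i=\text{odd integer}\}$ *walls*, and let $G$ be the group of products of an even number of reflections in walls. The following properties hold.

- $\omega$ maps each cube $m+[-1,1]^{n-1}$ bi-Lipschitzly onto a closed hemisphere. This is the upper hemisphere exactly when $m\in\Gamma$.
- The fibres of $Z:\mathbb R^n\to\mathbb R^n\setminus\{0\}$ are the $G$-orbits.
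- $Z(0)=e_n$ and $DZ(0)=I$.
- Off the walls, $Z$ is smooth and

$$|D^2Z(x)|\le C(n)\,|DZ(x)|/\operatorname{dist}(x,\text{walls}). \tag{4}$$

To apply Theorem 6, we move the preimages of the upper half-space $\mathbb H=\{t>0\}$ far apart while keeping the distortion on them bounded. Let $\pi(w)=(2w,1-|w|^2)/(1+|w|^2)$ be inverse stereographic projection. Let $\sigma_\Lambda$ be the Möbius map of $S^{n-1}$ with $\sigma_\Lambda(\pi(w))=\pi(\Lambda w)$. For $\Lambda\ge1$ put

$$\omega_\Lambda(y)=\sigma_\Lambda(\omega(y/\Lambda)),\qquad Z_\Lambda(y,t)=e^t\omega_\Lambda(y).$$

Then $\omega_\Lambda$ is admissible and $DZ_\Lambda(0,t)=e^tI$.

As $\Lambda\to\infty$, $\omega_\Lambda(y)\to\pi(y/2)$ in $C^2$ on $\{|y|\le3\}$. The limit is an embedding that maps $\{|y|\le2\}$ onto the closed upper hemisphere. Also, $\sigma_\Lambda$ maps the lower hemisphere into itself. Hence, for $\Lambda\ge\Lambda_0(n)$, the set $Z_\Lambda^{-1}(\mathbb H)$ is the disjoint union of the images of smooth inverse branches

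$$\operatorname{Log}_m:\mathbb H\to\{|y-m|<3\},\qquad m\in\Lambda\Gamma.$$

Each has last coordinate $\log|x|$. By homogeneity and the $C^2$ convergence,

$$H_{\operatorname{Log}_m}\le H_0,\qquad|D\operatorname{Log}_m(x)|\le\frac{H_0}{|x|},\qquad|D^2\operatorname{Log}_m(x)|\le\frac{H_0}{|x|}|D\operatorname{Log}_m(x)|, \tag{5}$$

where $H_0$ depends on $n$ but **not on $\Lambda$**.

Take $R$ and $\varepsilon$ from Theorem 6 for this $H_0$, and then fix $\Lambda\ge\max(\Lambda_0,R)$. The rays $\ell_m=\{m\}\times[0,\infty)$, $m\in\Lambda\Gamma$, have disjoint tubes $N_R(\ell_m)$. Let $T$ be their union.

### 4.2. A map equal to the identity in a half-space

Fix a Lipschitz self-map $p$ of $\mathbb R^{n-1}$ such that $p-\mathrm{id}$ is bounded and $p(y)=m$ whenever $|y-m|\le3$ with $m\in\Lambda\Gamma$. The next lemma extends [NS2, Theorem 5] to all dimensions.

**Lemma 7.** *There are $t_*>0$ and a quasiregular map $g$ of $\mathbb R^n$ such that $g=\mathrm{id}$ for $t\le0$, $g-\mathrm{id}$ is bounded for $t\le t_*$, and $g(y,t)=(p(y),0)+Z_\Lambda(y,t)$ for $t\ge t_*$.*

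*Proof.* We first define a planar map $(u,v)$ of the variables $(s,t)\in[0,2]\times[0,\infty)$.

Divide $[0,2]\times[0,1]$ into three triangles by joining $(2,0)$ to $(0,1)$ and to $(1,1)$. Let $(u,v)$ be affine on each triangle, fix $(0,0)$ and $(2,0)$, and send

$$(0,1)\mapsto(0,e),\qquad(1,1)\mapsto(1+e,0),\qquad(2,1)\mapsto(2,-e).$$

On the three triangles, $u_s$ equals $1$, $1+e$ and $1-e$, and the Jacobian equals $e$, $e^2-e$ and $e^2-e$. For $t\ge1$ put

$$u=s+e^t\min(s,2-s),\qquad v=e^t(1-s).$$

Here $|u_s|\ge e^t-1$, and the Jacobian is $e^{2t}+e^t(1-s)\ge e^t(e^t-1)$.

Extend to all $s\in\mathbb R$ so that $u-s$ is odd, $v$ is even, and both are $4$-periodic. Almost everywhere, **$u_s$ and $v$ have the same sign**. For $t\ge0$ define

$$g_0(y,t)=\Big(u(y_1,t),\dots,u(y_{n-1},t),\ \min_i|v(y_i,t)|\cdot\prod_i\operatorname{sgn}v(y_i,t)\Big).$$

This map is locally Lipschitz, with $|Dg_0|=O(e^t)$. Almost everywhere on the set where the minimum is attained at the index $i$, its Jacobian equals

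$$J_{(u,v)}(y_i,t)\prod_{j\ne i}u_s(y_j,t)\operatorname{sgn}v(y_j,t).$$

This is at least a positive constant times $e^{nt}$. Since $g_0(y,0)=(y,0)$, we can extend $g_0$ by the identity to a quasiregular map of $\mathbb R^n$. For $t\ge1$ it equals $(y,0)+e^th_{q_0}(y)$.

Let $S=\operatorname{diag}(\Lambda,\dots,\Lambda,1)$ and $g_1=Sg_0S^{-1}$. Join $Sh_{q_0}(\cdot/\Lambda)$ to $\omega_\Lambda$ by the following path of admissible maps:

1. Deform $S$ linearly to $I$.
2. Deform $q_0$ linearly to $q_1$.
3. Multiply the resulting map $h$ by $|h|^{-\alpha}$, for $0\le\alpha\le1$.
4. Postcompose with $\sigma_\lambda$, for $1\le\lambda\le\Lambda$.

Write this path as $h^\tau$, $1\le\tau\le2$, extended to be constant for other $\tau$. The map $(y,\tau)\mapsto h^\tau(y)$ is bounded and Lipschitz, and $\Delta(h^\tau)$ has a uniform positive lower bound. Similarly, let $p^\tau$ move linearly from $\mathrm{id}$ to $p$.

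For small $\delta>0$, put $g=g_1$ for $t\le1/\delta$, and

$$g(y,t)=(p^{\delta t}(y),0)+e^th^{\delta t}(y)\qquad\text{for }t\ge1/\delta.$$

In the latter region, $e^{-t}Dg$ differs by $O(\delta+e^{-1/\delta})$ from a bounded matrix with determinant $\Delta(h^{\delta t})$. So $g$ is quasiregular when $\delta$ is small. Take $t_*=2/\delta$. ∎

### 4.3. Applying the straightening theorem

For large $a>0$, put $f=Z_\Lambda-ae_n$ in case (a) and $f=g-ae_n$ in case (b). Let $\Pi=\{t>-R\}$, so that $T\subset\Pi$.

If $a$ is large, then $f(y,t)\in\Pi$ forces $t>t_*$ and $Z_\Lambda(y,t)\in\mathbb H$. Thus $f^{-1}(\Pi)$ is the disjoint union of the sets $\phi_m(\Pi)\subset N_3(\ell_m)\cap\mathbb H$, where

$$\phi_m(x)=\operatorname{Log}_m(x+ae_n)\ \text{ in (a)},\qquad\phi_m(x)=\operatorname{Log}_m(x+ae_n-(m,0))\ \text{ in (b)}.$$

The argument of $\operatorname{Log}_m$ has modulus greater than $a-R$. So (5) gives hypothesis (i) of Theorem 6 for large $a$.

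For hypothesis (ii), note that $x\notin T$ implies $f(x)\notin\Pi$. In case (b), $f$ acts as a translation on the rest of the orbit, so (ii) holds.

In case (a), $f^2(x)\in B=\overline B(-ae_n,1)$. For large $a$, $f$ is smooth near $B$, maps $B$ into itself, and has $|Df|\le\frac12$ there. Its fixed point $\xi\in B$ lies on the invariant $t$-axis, so $Df(\xi)$ is conformal. Hence $H_f(z)\le1+C'|z-\xi|$ on $B$ for some $C'$. It follows that $H_{f^k}\le\prod_{j\ge0}(1+C'2^{-j})$ on $B$ for all $k$, which gives (ii).

Theorem 6 now provides a uqr map $F=\Theta f\Theta^{-1}$. It takes values infinitely often, so it is of transcendental type. Since $\Theta=\mathrm{id}$ on $\{t\le0\}$, the map $F$ omits $-ae_n$ in case (a), and is a translation on $\{t\le0\}$ in case (b).

For large $r$ we have $f(re_n)=(e^r-a)e_n$ and $M(r,f)=O(e^r)$. Together with $|\Theta-\mathrm{id}|\le1$, this gives $\log M(r,F)=r+O(1)$.

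Normality is preserved by the conjugacy, so we may describe the Fatou set using $f$. The open sets

$$U_k=\mathbb R^n\setminus f^{-k}\Big(\bigcup_m\overline{N_3(\ell_m)}\Big)$$

increase with $k$. On their union $U$, the iterates converge locally uniformly to $\xi$ in case (a) and to $\infty$ in case (b).

The complement of $U_k$ lies in $T_k$. For each component $W$ of $T_k$, the set

$$W\cap U_k=\phi_W\big(N_R(\ell_W)\setminus\overline{N_3(\ell_W)}\big)$$

is connected. So every locally constant function on $U_k$ extends to a locally constant function on $\mathbb R^n$, and $U_k$ is connected. Moreover, every point of $W$ is within $R\varepsilon^k$ of $U_k$.

Thus $U$ is a dense connected subset of the Fatou set. The Fatou set is therefore connected and dense, and by normality the convergence extends to all of it. This proves (a) and (b). ∎

## 5. Interpolation between power maps

In Sections 5–7 we may take any $n\ge2$.

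**Lemma 8.** *There are $b\ge1$, $\rho\in(0,\frac16)$ and a locally Lipschitz, $G$-invariant quasiregular map $E:\mathbb R^n\to\mathbb R^n$ such that:*

- *$E(x)=Z(x)$ for $t\le-b$, and $E(x)=Z(3x)$ for $t\ge b$;*
- *the zero set of $E$ is $\mathcal Z=(\frac13\Gamma\setminus\Gamma)\times\{0\}$;*
- *$E$ is a similarity on $B(z,\rho)$ for each $z\in\mathcal Z$.*

*Proof.* Multiplication by $3$ maps walls to walls, so it conjugates $G$ into itself. Thus $P(Z(x))=Z(3x)$ and $P(0)=0$ define Mayer's quasiregular power map [M].

The finite set $P^{-1}(e_n)=Z(\frac13\Gamma\times\{0\})$ lies on the unit sphere and contains $e_n$. Since $\frac13\Gamma$ misses the walls, $P$ is a smooth local diffeomorphism at each point of this set. Also $DP(e_n)=3I$.

Choose compactly supported diffeomorphisms $\alpha_1,\alpha_2$ of $\mathbb R^n$ as follows. Near $0$, $\alpha_1(x)=e_n+x/3$, and $\alpha_1$ fixes each point of $P^{-1}(e_n)\setminus\{e_n\}$. Near $e_n$, $\alpha_2(x)=x-e_n$.

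Then $Q=\alpha_2P\alpha_1$ equals $P$ near infinity, and $DQ(0)=I$. Its zeros are $0$ and the points of $P^{-1}(e_n)\setminus\{e_n\}$. By Lemma 4, we can modify $Q$ to be the identity near $0$ without changing its zeros.

Now $E=Q\circ Z$ has the first two properties. For the third, apply Lemma 4 near one zero in each of the finitely many $G$-orbits in $\mathcal Z$, and extend the change by $G$-invariance. ∎

Let $d_1\ge3$ be a power of $3$, and put $d_k=3^{k-1}d_1$. Let $0<t_1<t_2<\cdots$ tend to infinity, with the intervals

$$\Sigma_k=[t_k-b/d_k,\ t_k+b/d_k]$$

pairwise disjoint. Put $t_0=-\infty$. Let $\lambda:\mathbb R\to\mathbb R$ be the continuous function with $\lambda(0)=0$ and slope $d_k$ on $(t_{k-1},t_k)$. Define a bijection $L$ of $\mathbb R^n$ by

$$L(y,t)=(d_ky,\lambda(t))\qquad\text{for }t_{k-1}<t\le t_k.$$

It is locally a similarity away from the heights $t_k$. Define $f(0)=0$ and

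$$f(Z(x))=\begin{cases}e^{\lambda(t_k)}E\big(d_k(x-t_ke_n)\big),&t\in\Sigma_k,\\ Z(Lx),&t\notin\bigcup_k\Sigma_k.\end{cases} \tag{6}$$

The right side is $G$-invariant, so $f$ is well defined. The first formula remains valid for all $t$ between $\Sigma_{k-1}$ and $\Sigma_{k+1}$. Near $0$, $f$ is an iterate of $P$. Thus $f$ is locally Lipschitz and quasiregular, with $H(f)\le H(E)H(Z)$. It has infinitely many zeros, so it is of transcendental type.

## 6. Proof of Theorem 1(c)

The plan is to send all of each interpolation shell, apart from small neighbourhoods of the zeros, into a trap. We then change coordinates so that passages through these neighbourhoods are conformal.

**Parameters.** By (4), Lemma 4 applies to $Z$ with uniform constants on all balls $B(z,r)$ with $2r\le\operatorname{dist}(z,\text{walls})$. Let $\kappa$ be the resulting constant. By periodicity, $|\log|E||$ is bounded on $\{|t|\le b\}\setminus\bigcup_{z\in\mathcal Z}B(z,\kappa\rho)$. Choose $d_1$ larger than this bound and larger than $b$.

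Put $t_1=10$. Given $t_1,\dots,t_k$, choose any integer $j_k\ge1$. Let $t_{k+1}$ be the image of $t_k+3$ under the $j_k$th iterate of $t\mapsto\lambda(t_k)+d_{k+1}(t-t_k)$. Then $t_{k+1}=\lambda^{j_k}(t_k+3)$.

Let $I_k=[t_k-1,t_k+1]$, which contains $\Sigma_k$ in its interior. Put $n_k=j_1+\dots+j_{k-1}$. Since $\lambda^{-1}$ is increasing and $\frac13$-Lipschitz,

$$\lambda^{-j_k}(I_{k+1})\subset[t_k+2,t_k+4].$$

So the intervals $\lambda^{-n_k}(I_k)$ are disjoint and ordered from left to right. They converge to a point $\tau\le10+\sum_k3^{1-n_k}<15$, and they all lie in $[9,\tau)$. Since $\lambda(9)\ge27$,

$$\text{the intervals }\lambda^j(I_k),\ j\in\mathbb Z,\ k\ge1,\text{ are pairwise disjoint and miss the orbit of }\tau. \tag{7}$$

Put

$$S=\Big\{x:\log|x|\in\bigcup_kI_k\Big\},\qquad V=\Big\{x:\log|x|\in\bigcup_{j,k\ge1}\lambda^j(I_k)\Big\}.$$

Then $S$ is closed, $V\cap S=\emptyset$ and $f(V)\subset V$.

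**A change of coordinates.** Let $\mathcal B_0$ be the family of balls $t_ke_n+d_k^{-1}B(z,\rho)$, with $k\ge1$ and $z\in\mathcal Z$. Let

$$\mathcal B=\{L^{-j}(B):B\in\mathcal B_0,\ j\ge0\}.$$

By (7), each $L^{-j}$ is a similarity on $\mathbb R^{n-1}\times I_k$, and $\mathcal B$ is a family of disjoint round balls. Each has radius $\rho/D$, with $D$ a power of $3$, and the $y$-coordinate of its centre lies in $\frac1{3D}\Gamma$. Its centre is therefore at distance at least $1/(3D)>2\rho/D$ from the walls. The family is $G$-invariant, because multiplication by $D$ conjugates $G$ into itself.

For one ball $B$ in each $G$-orbit, let $\tilde Z$ be the modification of $Z|_B$ given by Lemma 4. Put $\Theta=\tilde Z\circ(Z|_B)^{-1}$ on $Z(B)$, and $\Theta=\mathrm{id}$ outside all these sets.

In a bounded region, only finitely many of the sets $Z(B)$ have diameter above any given positive number. So the bijection $\Theta$ is a locally uniform limit of diffeomorphisms with uniformly bounded distortion, and is therefore quasiconformal. It is the identity on $V$. Moreover, $\Theta\circ Z$ is a similarity on the concentric ball $\kappa B$, for every $B\in\mathcal B$.

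**The map.** Let $\mathcal C=\bigcup_{B\in\mathcal B_0}Z(\kappa B)$. Its closure lies in the interior of $S$. Since $\lambda(I_k)\supset[\lambda(t_k)-d_1,\lambda(t_k)+d_1]$, the choice of $d_1$ gives $f(S\setminus\mathcal C)\subset V$. Define

$$h=\begin{cases}\Theta^{-1}\circ f&\text{on }S,\\ f&\text{elsewhere,}\end{cases}\qquad\qquad F=\Theta h\Theta^{-1}.$$

Then $h=f$ outside $\mathcal C$. So $h$ and $F$ are quasiregular of transcendental type.

**Uniformity.** We prove by induction on $m$ that

$$H(F^m)\le H(\Theta)^2H(Z)^4H(h).$$

The case $m=0$ is trivial. We estimate $H_{F^m}(\Theta(x))$ for almost every $x=Z(w)$.

Suppose first that $x,h(x),\dots,h^{m-1}(x)$ all avoid $\mathcal C$. At most one of these points lies in $S$, because the orbit stays in $V$ afterwards. Along a stretch of the orbit outside $S$, the iterate of $h$ is locally $Z\circ(\text{similarity})\circ Z^{-1}$. Hence $H_{h^m}(x)\le H(Z)^4H(h)$, as required.

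Otherwise, let $j<m$ be minimal with $h^j(x)\in\mathcal C$. The earlier points of the orbit avoid $S$, since the orbit has not entered $V$. So $L^jw\in\kappa B$ for some $B\in\mathcal B_0$, and $\Theta\circ Z$ is a similarity near $w$. Near $w$ we also have

$$F^{j+1}\circ(\Theta\circ Z)=f\circ Z\circ L^j.$$

The right side is a similarity, by (6) and Lemma 8. Thus $F^{j+1}$ is a similarity near $\Theta(x)$, and the bound follows from the inductive hypothesis for $m-j-1$.

**Wandering domains.** It suffices to study $h$. Let $Y_j=\{x:\log|x|=\lambda^j(\tau)\}$ for $j\ge0$. By (7), every point of $Y_j$ escapes to infinity.

The $Z$-images of the centres of the balls in $\mathcal B$ are eventually mapped to the fixed point $0$. Those with $\log|x|=\lambda^{j-n_k}(t_k)$ accumulate at every point of $Y_j$ as $k\to\infty$. So the iterates are not normal at any point of $Y_j$.

For $j\ge1$, the iterates tend to infinity uniformly on the open ring $\{\log|x|\in\lambda^j(\operatorname{int}I_1)\}$. The Fatou component $U_j$ containing this ring lies between $Y_{j-1}$ and $Y_j$. Hence the $U_j$ are distinct, bounded and hollow, and $h(U_j)\subset U_{j+1}$.

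**Growth.** We have $\log M(e^t,h)=\lambda(t)$ when $t\notin\bigcup_k\operatorname{int}I_k$. Also, $\Theta$ changes $\log|x|$ by at most $1$. By the maximum principle,

$$\log M(e^t,F)\le\lambda(t+3)+1\le d_{k+1}(t+3)+1\qquad\text{for }t_k\le t+3\le t_{k+1}.$$

The $d_k$ are fixed in advance, while $t_2,t_3,\dots$ can be made as large as we wish by the choice of the $j_k$. This gives $M(r,F)\le r^{\nu(r)}$ for large $r$, and completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

We again start from (6). This time we join the escaping rings by a forward invariant system of narrow passages along the $t$-axis.

**Parameters.** Fix an integer $N\ge\max(2,\beta+1)$ and choose $d_1>8b$. Put

$$D_j=d_1^{N^j}\quad(j\ge0),\qquad K_j=\{k:D_{j-1}\le d_k<D_j\}\quad(j\ge1).$$

The zeros of $E$ have $|y|\ge\frac23$. So there is $c\ge0$ with $\log|E|\ge-c$ on $\{|y|\le\frac12,\ |t|\le b\}$. Define inductively

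$$u_1=c+4,\qquad t_k=u_j-3b/d_k\ \ (k\in K_j),\qquad u_{j+1}=\lambda(u_j).$$

This is consistent: $u_{j+1}\ge3u_j$, so later choices do not affect $\lambda(u_j)$.

For $k\in K_j$ we have $\Sigma_k=[u_j-4b/d_k,\ u_j-2b/d_k]$. These intervals are disjoint and lie in $(u_j-\frac12,\ u_j-1/D_j)$. With $p_j=u_je_n$, it follows that

$$f(Z(x))=Z\big(p_{j+1}+D_j(x-p_j)\big)\qquad\text{for }u_j-1/D_j\le t\le u_{j+1}-\tfrac12. \tag{8}$$

**The domain.** For $j\ge1$ define slabs, double cones and balls by

$$S_j=\{u_j+\tfrac12<t<u_{j+1}-\tfrac12\},\qquad C_j=\{8b|y|<|t-u_j|<1\},\qquad B_j=B(p_j,D_j^{-2}).$$

Their union is open and contains the part of the $t$-axis with $t>u_1-1$. Choose $\delta\in(0,\frac14)$ so that this union contains $\{|y|<\delta,\ u_1-\frac12\le t\le u_2\}$. Put

$$Y=\{|y|<\delta,\ t<u_1-\tfrac12\},\qquad\Omega=Y\cup\bigcup_j(S_j\cup C_j\cup B_j).$$

The set $\Omega$ is open and connected, and it contains the $t$-axis.

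**The map.** Let $\gamma$ be a radial bi-Lipschitz homeomorphism of $\mathbb R^{n-1}$ with $|\gamma(y)|\le|y|$, such that $\gamma(y)=y/d_1$ for $|y|\le\frac14$ and $\gamma(y)=y$ for $|y|\ge\frac12$. Put $\chi_1(y,t)=(\gamma(y),t)$. Put

$$\chi_2(x)=p_j+(D_j|x-p_j|)^{2N-1}(x-p_j)\qquad\text{on }B(p_j,1/D_j),$$

and $\chi_2=\mathrm{id}$ outside these balls. Then $H(\chi_2)=2N$, so $\chi=\chi_2\chi_1$ is quasiconformal. It maps each of $Y$, $S_j$, $C_j$ and $B_j$ into itself.

The map $\chi$ is the identity outside $\{|y|\le\frac12\}$, and $Z$ is injective on this cylinder. Put $\hat\chi=Z\chi Z^{-1}$ on the image of the cylinder, and $\hat\chi=\mathrm{id}$ elsewhere. Then $\hat\chi$ is quasiconformal, and $F=f\circ\hat\chi$ is quasiregular of transcendental type.

**Claim.** $F(Z(\Omega))\subset Z(\Omega)$.

*Slabs.* On $S_j$ we have $\log|F\circ Z|=\lambda(t)$. Since $\lambda$ is expanding and $\lambda(u_i)=u_{i+1}$, we get $F(Z(S_j))\subset Z(S_{j+1})$.

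*Balls.* We have $\chi(B_j)\subset B(p_j,D_j^{-2N-1})$. By (8) and the identity $D_j^{-2N}=D_{j+1}^{-2}$, we get $F(Z(B_j))\subset Z(B_{j+1})$.

*The cylinder.* On $Y$ we have $F(Z(y,t))=Z(y,d_1t)$ and $d_1t<u_2$. This point lies in $Z(\Omega)$ by the choice of $\delta$.

*Cones.* Since $\chi(C_j)\subset C_j$, it suffices to consider $z=f(Z(x))$ for $x=(y,t)\in C_j$. There are three cases.

- If $|t-u_j|<1/D_j$, then $z\in Z(C_{j+1})$ by (8).
- If $t\ge u_j+1/D_j$, then $u_{j+1}+1\le\log|z|<u_{j+2}-\frac12$. So $z\in Z(S_{j+1})$.
- If $t\le u_j-1/D_j$, then $\log|z|\le u_{j+1}-1$ by (8) and the maximum principle. If $t\in\Sigma_k$, then $|t-u_j|\le4b/d_k$, so $|d_ky|<\frac12$. Hence, whether or not $t$ lies in some $\Sigma_k$, (6) gives
$$\log|z|\ge\lambda(u_j-1)-c\ge3(u_j-1)-c>u_j+\tfrac12.$$
So $z\in Z(S_j)$.

This proves the claim.

**The component.** The forward invariant domain $Z(\Omega)$ misses the lower half of the unit ball, which has positive capacity. So $Z(\Omega)$ lies in an invariant quasi-Fatou component $U$. This component contains arbitrarily large spheres centred at $0$. Hence $U$ is unbounded and all its complementary components are bounded. As $J(F)\ne\emptyset$, $U$ is hollow.

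The set $A(F)$ has an unbounded component, which must meet one of these spheres. On the other hand, $U$ contains the fixed point $e_n=Z(0)$, which is not in $A(F)$. Since $U$ is connected, it meets $\partial A(F)$. Therefore $J(F)\ne\partial A(F)$.

**Growth.** The slope of $\lambda$ increases by $2d_k$ at $t_k$, and $\#K_j\le ND_{j-1}$. So

$$u_{j+1}\le D_{j-1}u_j+\sum_{k\in K_j}2d_k(u_j-t_k)\le(1+6bN)D_{j-1}u_j.$$

It follows that

$$\log u_{j+1}\le\sum_{i<j}\log D_i+O(j)=(1+o(1))\frac{\log D_j}{N-1}.$$

If $u_j+1\le\log r\le u_{j+1}+1$, then $\log M(r,F)\ge\lambda(u_j+1)\ge D_j$. Thus the lower limit in (1) is at least $N-1\ge\beta$. ∎

## 8. Proof of Theorem 3

Bergweiler and Nicks divide maps of transcendental type according to whether they have the *pits effect*. We need only the following two of their results.

- If $f$ does not have the pits effect, then all the conclusions of Theorem 3 hold [BN, Section 1].
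- If $f$ has the pits effect, then there is an integer $N_0$ such that, for every $\epsilon>0$ and all large $R$, the set $\{R\le|x|\le2R:|f(x)|\le R^2\}$ can be covered by $N_0$ balls of radius $\epsilon R$ [BN, Theorem 8.1].

We may therefore assume that there are arbitrarily large $r$ with $|f(x)|>2r$ on $\{|x|=r\}$. For such $r$ put

$$V=B(0,2r),\qquad U=B(0,r)\cap f^{-1}(V).$$

Then $f:U\to V$ is proper, of some degree $d$. The map $f$ takes some value infinitely often. So, for all large such $r$, $d$ exceeds the inner dilatation $K_I(f)$, and $V$ meets $J(f)$.

**An invariant measure.** For $u\in\mathcal X=C(V)\cap W^{1,n}(V)$ define

$$\mathcal Lu(z)=\frac1d\sum_{x\in U\cap f^{-1}(z)}i(x,f)\,u(x),\qquad z\in V,$$

where $i(x,f)$ is the local index. The operator $\mathcal L$ is positive and fixes constants.

For smooth $u$, the push-forward $\mathcal Lu$ is continuous and belongs to $W^{1,n}_{\rm loc}(V)$. This is [HKM, Chapter 14] for $u$ compactly supported in $U$, and the general case follows because $f|_U$ is proper. Outside the relatively closed null set of branch values, $\mathcal Lu$ is the average of the functions $u\circ g_i$ over the $d$ local inverses $g_i$. These satisfy $|Dg_i|^n\le K_I(f)J_{g_i}$. Jensen's inequality and a change of variables give

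$$\|\nabla\mathcal Lu\|_{L^n(V)}\le\vartheta\,\|\nabla u\|_{L^n(U)},\qquad\vartheta=(K_I(f)/d)^{1/n}<1. \tag{9}$$

Since $\overline U\subset V$, mollification shows that $\mathcal L$ maps $\mathcal X$ into itself and that (9) holds on $\mathcal X$.

Write $u_V$ for the mean of $u$ over $V$. We have $\int_V\mathcal Lu=d^{-1}\int_UuJ_f$. By higher integrability [IM2], the Jacobian $J_f$ lies in $L^s(U)$ for some $s>1$. Applying the Hölder and Sobolev–Poincaré inequalities to $u-u_V$ gives

$$|(\mathcal Lu)_V-u_V|\le C\|\nabla u\|_{L^n(V)}.$$

By (9), the means of $\mathcal L^ku$ therefore converge geometrically. By the Poincaré inequality, $\mathcal L^ku$ converges in $W^{1,n}(V)$ to a constant $\mu(u)$, and

$$|\mu(u)|\le C\|u\|_{W^{1,n}(V)}.$$

The functional $\mu$ is positive, with $\mu(1)=1$ and $|\mu(u)|\le\sup_U|u|$. So it is a probability measure with compact support $S\subset\overline U$. If $u\in C_0^\infty(V)$ and $u\ge1$ on $S$, then $1\le\mu(u)\le C\|\nabla u\|_{L^n(V)}$. Hence **$S$ has positive capacity**.

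**Claim.** *If an open set $N$ meets $S$, and $k_i\to\infty$, then $V\setminus\bigcup_if^{k_i}(N)$ has capacity zero.*

Take $u\in C_0^\infty(N\cap V)$ with $\mu(u)=1$. The function $\mathcal L^ku$ vanishes outside $f^k(N)$. Let $K$ be a compact subset of $V\setminus\bigcup_if^{k_i}(N)$, and let $\zeta\in C_0^\infty(V)$ equal $1$ on $K$. The continuous functions $\zeta\cdot(1-\mathcal L^{k_i}u)$ equal $1$ on $K$ and tend to $0$ in $W_0^{1,n}(V)$. So $K$ has capacity zero, which proves the claim.

**Positive capacity.** Let $N$ be an open neighbourhood of a point of $S$, and put $O=\bigcup_{k\ge1}f^k(N)$. By the claim, $X=V\setminus O$ has capacity zero. Since $O$ is forward invariant,

$$O\supset\bigcup_{k\ge1}f^k(V)\setminus\bigcup_{k\ge1}f^k(X).$$

Quasiregular images and countable unions of sets of capacity zero have capacity zero [R]. As $V$ meets $J(f)$, the complement of $O$ has capacity zero. Thus $S\subset J(f)$, and $J(f)$ has positive capacity.

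**Perfectness.** Suppose that $N\cap J(f)=\{x\}$ for an open set $N$. By complete invariance, $J(f)\cap\bigcup_kf^k(N)$ is countable. The rest of $J(f)$ has capacity zero, because $x\in J(f)$. This contradicts the positive capacity of $J(f)$.

**Iterates.** The inclusion $J(f^p)\subset J(f)$ is immediate from the definition. Conversely, let $N$ be an open neighbourhood of $x\in J(f)$. Since $S$ has positive capacity, some $f^j(N)$ meets $S$. Apply the claim to $f^j(N)$ with $k_i=pi-j$, for large $i$. It shows that $V\setminus\bigcup_if^{pi}(N)$ has capacity zero. This holds for arbitrarily large balls $V$, so $x\in J(f^p)$. ∎

## References

[Ba1] I. N. Baker, *The domains of normality of an entire function*, Ann. Acad. Sci. Fenn. Ser. A I Math. 1 (1975).

[Ba2] I. N. Baker, *An entire function which has wandering domains*, J. Austral. Math. Soc. Ser. A 22 (1976).

[Be] W. Bergweiler, *Karpińska's paradox in dimension 3*, Duke Math. J. 154 (2010).

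[BDF] W. Bergweiler, D. Drasin and A. Fletcher, *The fast escaping set for quasiregular mappings*, Anal. Math. Phys. 4 (2014); arXiv:1308.2860.

[BFN] W. Bergweiler, A. Fletcher and D. A. Nicks, *The Julia set and the fast escaping set of a quasiregular mapping*, Comput. Methods Funct. Theory 14 (2014); arXiv:1309.4601.

[BN] W. Bergweiler and D. A. Nicks, *Foundations for an iteration theory of entire quasiregular maps*, Israel J. Math. 201 (2014); arXiv:1210.3972.

[BR] W. Bergweiler and L. Rempe, *The escaping set in transcendental dynamics*, arXiv:2507.11370.

[BuFN] J. Burkart, A. N. Fletcher and D. A. Nicks, *Interpolating quasiregular power mappings*, arXiv:2411.10190.

[DS] D. Drasin and S. Sastry, *Periodic quasiregular mappings of finite order*, Rev. Mat. Iberoamericana 19 (2003).

[FM] A. N. Fletcher and G. J. Martin, *Cantor's onion: a uniformly quasiregular map whose Julia set is a Cantor set of spheres*, arXiv:2611.08773.

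[FN] A. Fletcher and D. A. Nicks, *Quasiregular dynamics on the n-sphere*, Ergodic Theory Dynam. Systems 31 (2011); arXiv:0909.0217.

[HKM] J. Heinonen, T. Kilpeläinen and O. Martio, *Nonlinear Potential Theory of Degenerate Elliptic Equations*, Oxford University Press, 1993.

[IM] T. Iwaniec and G. Martin, *Quasiregular semigroups*, Ann. Acad. Sci. Fenn. Math. 21 (1996).

[IM2] T. Iwaniec and G. Martin, *Geometric Function Theory and Non-linear Analysis*, Oxford University Press, 2001.

[M] V. Mayer, *Uniformly quasiregular mappings of Lattès type*, Conform. Geom. Dyn. 1 (1997).

[MP] G. Martin and K. Peltonen, *Examples of uniformly quasiregular mappings with Fatou set having infinitely many components*, arXiv:2606.27746.

[N] D. A. Nicks, *Uniformly quasiregular maps of $\mathbb R^n$ with Cantor Julia sets*, arXiv:2607.22223.

[NS1] D. A. Nicks and D. J. Sixsmith, *Hollow quasi-Fatou components of quasiregular maps*, arXiv:1505.08114.

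[NS2] D. A. Nicks and D. J. Sixsmith, *Periodic domains of quasiregular maps*, arXiv:1509.06723.

[OP] Y. Okuyama and P. Pankka, *Equilibrium measures for uniformly quasiregular dynamics*, J. London Math. Soc. 89 (2014).

[R] S. Rickman, *Quasiregular Mappings*, Springer, 1993.
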